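\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Fathi's problem on non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fathi proved that the kernel of the mass-flow homomorphism is a simple group in dimensions at least three, and asked what happens on surfaces. Floer theory has since shown that it is not simple on orientable surfaces. We prove that it is not simple on non-orientable surfaces either, and that it surjects onto $\R$. In particular, the group of area-preserving homeomorphisms of the projective plane is not simple. This was the last closed manifold for which the question was undecided.

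The strategy comes from the proof of the simplicity conjecture by Cristofaro-Gardiner, Humili\`ere and Seyfaddini: one finds a sequence of $C^0$-continuous invariants whose growth is controlled on a normal subgroup, and then a homeomorphism, twisting more and more near a point, on which they grow faster. Without an orientation there is no Calabi invariant, and their infinite twist becomes a commutator. We therefore replace both the invariants and the example. The new invariants are quasimorphisms that detect the cyclic order in which a map twists along three overlapping circles. Their construction is elementary.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The main theorem}

Let $\Sigma$ be a connected surface without boundary, not necessarily compact or orientable, and let $\mu$ be the area measure of a Riemannian metric on it. A compact surface with boundary is treated by passing to its interior. Write $\G(\Sigma)$ for the group of homeomorphisms that can be joined to the identity by a compactly supported isotopy preserving $\mu$.

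Fathi \cite{Fa} studied a homomorphism, called {\bf mass flow}, from $\G(\Sigma)$ to a quotient of $H_1(\Sigma;\R)$. All we need to know about it is that it vanishes on maps supported in a disc. Let $\K(\Sigma)$ be its kernel. These definitions make sense in every dimension and involve no orientation. Fathi proved that the kernel is simple in dimensions at least three, and asked about dimension two \cite[Appendix A.6]{Fa}. For orientable surfaces the answer is now known to be negative. This leaves the following.

\begin{question}\label{q:main}
Is $\K(\Sigma)$ simple when $\Sigma$ is non-orientable? In particular, is the group $\G(\RP^2)=\K(\RP^2)$ simple?
\end{question}

Our main result answers this question.

\begin{theo}\label{t:main}
For every $\Sigma$ and every closed disc $D\subset\Sigma$, there is a homomorphism $\Phi:\G(\Sigma)\to\R$ whose restriction to the subgroup of maps supported in $D$ is surjective.
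\end{theo}

\begin{corol}\label{c:simple}
The group $\K(\Sigma)$ is neither perfect nor simple. In particular, $\G(\RP^2)$ is not simple.
\end{corol}

Combined with Fathi's theorem, this gives a complete statement.

\begin{corol}
On a closed connected manifold of dimension $n\geq2$, equipped with a Riemannian volume measure, the kernel of mass flow is simple if and only if $n\geq3$.
\end{corol}

The non-orientable case is what is new in these results. The proof does not distinguish between the two cases, so it also recovers the known ones without Floer theory.

\subsubsection{Background}

Le Roux \cite{LR} showed that simplicity for the disc is equivalent to a quantitative fragmentation property. Entov, Polterovich and Py \cite{EPP} ruled out part of this property using $C^0$-continuous quasimorphisms. Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CGHS} then proved that the group of the disc is not simple, using spectral invariants from periodic Floer homology. The sphere followed in \cite{CGHS2}; see also Polterovich and Shelukhin \cite{PS}. All compact orientable surfaces were treated by Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS}.

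Later work produced homomorphisms onto $\R$, including extensions of the Calabi homomorphism \cite{CGHMSS2,MT}. Edtmair and Seyfaddini \cite{ES} showed that the abelianization is the same for all connected open oriented surfaces, and applied this to helicity.

All of these works assume that the surface carries an area form. So does the discussion of other surfaces in \cite[Section 7.1]{CGHS}, and Question~\ref{q:main} is not considered there. On non-orientable surfaces, Brandenbursky \cite{Br} has recently constructed quasimorphisms from surface braid groups. To prove non-simplicity one needs continuous quasimorphisms that are non-trivial on smaller and smaller discs, and we know of no earlier construction of these in the non-orientable setting.

Among closed surfaces, mass flow is trivial only for $S^2$ and $\RP^2$. Hence $\RP^2$ was the only closed manifold for which it was not known whether the identity component of the group of measure-preserving homeomorphisms is simple.

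\subsubsection{The case of non-orientable surfaces}\label{s:nonor}

The known obstructions to simplicity grew out of the Calabi invariant. That invariant changes sign under conjugation by a reflection. On a non-orientable surface a disc can be moved back onto itself by a reflection, so there is no Calabi homomorphism.

The test example of \cite{CGHS} disappears for the same reason. Take polar coordinates around a point of the round $\RP^2$, and let
\[\phi_u(r,\theta)=(r,\theta+u(r)),\]
where $u$ vanishes outside a small disc and may tend to infinity at the centre. The subgroup $SO(3)\subset\G(\RP^2)$ contains an element $\sigma$ acting on this disc as a reflection. Then $\sigma\phi_u\sigma^{-1}=\phi_u^{-1}$, and so
\[\phi_u=\phi_{u/2}\,\sigma\,\phi_{u/2}^{-1}\,\sigma^{-1}.\]
Thus every such twist, finite or infinite, is a single commutator. One might conclude from this that $\G(\RP^2)$ should be simple. Theorem~\ref{t:main} shows that there is an obstruction which survives a change of orientation.

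\subsubsection{Quasimorphisms and automatic continuity}

The proof has two further consequences, which hold in particular for the projective plane and the Klein bottle.

\begin{corol}\label{c:qm}
Let $\Sigma$ be closed.
\begin{enumerate}
\item There are infinitely many $C^0$-continuous homogeneous quasimorphisms on $\G(\Sigma)$ whose restrictions to the maps supported in a given disc are linearly independent.
\item The group $\G(\Sigma)$ admits a discontinuous homomorphism to $\R$. Hence it does not have the automatic continuity property.
\end{enumerate}
\end{corol}

\subsection{Idea of the proof}

\subsubsection{A proper normal subgroup}

The argument of \cite{CGHS} has three steps. First, there is a sequence of invariants $c_d$, each of which is $C^0$-continuous and so cannot see very small scales. Second, their growth in $d$ is controlled on a normal subgroup. Third, every scale is seen by some of them, so a map that twists more and more near a point makes them grow too fast.

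We follow this scheme. The next theorem supplies the invariants.

\begin{theo}\label{t:q}
Let $\Sigma$ be a closed connected surface and let $U\subset\Sigma$ be a non-empty open set. There is a function $q:\G(\Sigma)\to\R$ with the following properties.
\begin{enumerate}
\item Quasimorphism: $q$ is a homogeneous quasimorphism of defect at most $72$.
\item $C^0$ continuity: $q$ is continuous, and it vanishes on every map whose support has sufficiently small diameter.
\item Non-triviality: $q(f)\neq0$ for some diffeomorphism $f$ supported in $U$.
\end{enumerate}
\end{theo}

Applying this to a sequence of discs shrinking to a point gives quasimorphisms $q_1,q_2,\dots$. The maps $g$ for which the sequence $q_k(g)$ is bounded form a normal subgroup. It plays the role of the finite-energy homeomorphisms of \cite{CGHS}.

\subsubsection{Twisting along three circles}

Here is the example that replaces the twist. Draw three overlapping round circles, as in a Venn diagram, enclosing three different areas. Twist many times along the first, then along the second, then along the third, and repeat. A reflection changes the direction of each twist, but it does not change the cyclic order in which the three areas occur. Passing to the inverse reverses this order. The quasimorphism $q$ measures the difference.

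To define it, we fix a fine grid $\Gamma$ on $\Sigma$ and compare $\Gamma$ with $g(\Gamma)$ inside all area-preserving images of thin annuli around the three circles. We call these images {\bf walls}. Because area is preserved, every image of the grid crosses every wall, so it has a twisting number there. We then choose four points at random and keep only the walls that split them into two pairs. Walls that split them differently must cross each other, and this puts the large twists in a definite order. We count the longest sequence of large twists in one cyclic order, subtract the count for the other order, and average over the four points.

Several ingredients have precedents. Averaging over configurations of points is due to Gambaudo and Ghys \cite{GG}. Counting maximal families of copies of a pattern goes back to Brooks and to Epstein and Fujiwara \cite{EF}. Bestvina, Bromberg and Fujiwara \cite{BBF} combined such counts with subsurface projections, and chains of thick walls appear in \cite{PSZ}. Lemma~\ref{l:behr} below is a version of Behrstock's inequality \cite{Be}, and its proof adapts an argument of Leininger recorded in \cite{Ma}. Working with actual curves instead of isotopy classes is the idea of Bowden, Hensel and Webb \cite{BHW}; Jia and Webb \cite{JW} added area constraints to it on the sphere. Finally, Domat \cite{Do} used infinite products of twists to show that certain big mapping class groups are not perfect. We do not use the theorems of these papers.

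\subsubsection{Proof of Theorem~\ref{t:main}}

We now deduce the main theorem from Theorem~\ref{t:q}, using the standard facts recalled in Section~\ref{s:prelim}. As in \cite{CGHMSS2}, the homomorphism is obtained by passing to a quotient of a space of sequences.

Shrinking $D$, we may assume that it is a round disc with centre $o$, in coordinates in which $\mu$ is Lebesgue measure. If $\Sigma$ is closed, put $\Sigma_k=\Sigma$ for all $k$. Otherwise, exhaust $\Sigma$ by compact connected subsurfaces containing $D$ in their interiors, and let $\Sigma_k$ be the $k$-th of these with its boundary capped off by discs. Each $g\in\G(\Sigma)$ defines an element of $\G(\Sigma_k)$ for all large $k$.

Put $\Delta_0=D$. Given a round disc $\Delta_{k-1}$ centred at $o$, choose a closed round disc $D_k\subset\Int\Delta_{k-1}\setminus\{o\}$. Let $q_k$ be given by Theorem~\ref{t:q} for $\Sigma_k$ and $U=\Int D_k$. Then choose a round disc $\Delta_k\subset\Delta_{k-1}$ centred at $o$, of radius less than $1/k$ and disjoint from $D_k$, so small that $q_k$ vanishes on all maps supported in $\Delta_k$.

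Set $q_k(g)=0$ for the finitely many $k$ for which it is undefined. The defects of the $q_k$ are uniformly bounded, so
\[\Phi:\G(\Sigma)\longrightarrow\R^{\N}/\ell^\infty,\qquad g\longmapsto(q_k(g))_{k\in\N}\]
is a homomorphism.

Let $(b_k)$ be any real sequence. The group of area-preserving homeomorphisms supported in $\Int D_k$ is path-connected. On it, $q_k$ is continuous, homogeneous and not identically zero, so it takes every real value. Homogeneous quasimorphisms are additive on commuting elements. We can therefore choose $g_k$ supported in $\Int D_k$, inductively, so that
\[q_k(g_1\cdots g_k)=b_k .\]
The discs $D_k$ are disjoint and converge to $o$. Hence the infinite product $\phi=g_1g_2\cdots$ is an area-preserving homeomorphism supported in $\Int D$. The tail $g_{k+1}g_{k+2}\cdots$ is supported in $\Delta_k$ and commutes with $g_1\cdots g_k$. It follows that $q_k(\phi)=b_k$ for every $k$.

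So $\Phi$ is surjective on the maps supported in $D$. Its target is a rational vector space of dimension $2^{\aleph_0}$, and is therefore isomorphic to $\R$ as a group. This proves Theorem~\ref{t:main}. Corollary~\ref{c:simple} follows because maps supported in $D$ lie in $\K(\Sigma)$. \qed

\begin{proof}[Proof of Corollary~\ref{c:qm}]
On the maps supported in $D_k$, the function $q_k$ is non-zero while $q_1,\dots,q_{k-1}$ vanish. This gives the first item. For the second, take an unbounded sequence with $b_1=\dots=b_k=0$, and take $g_1=\dots=g_k=\id$. The resulting $\phi$ is supported in $\Delta_k$ and has $\Phi(\phi)\neq0$. Thus $\Phi$ is unbounded on every neighborhood of the identity.
\end{proof}

\subsubsection*{Organization of the paper}

Section~\ref{s:prelim} collects standard facts. In Section~\ref{s:walls} we introduce walls, twisting numbers and chains. In Section~\ref{s:cont} we define $q$ and prove the first two items of Theorem~\ref{t:q}. The third item is proved in Section~\ref{s:comp}. Section~\ref{s:questions} contains some remarks and questions.

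\section{Preliminaries about surfaces and quasimorphisms}\label{s:prelim}

From now on $\Sigma$ is closed and connected. We rescale so that $\mu(\Sigma)=1$, and write $\G=\G(\Sigma)$.

\subsection{The $C^0$ topology}

We equip $\G$ with the distance $d_{C^0}(g,g')=\max_z d(g(z),g'(z))$. This makes it a path-connected topological group, so it is generated by any neighborhood of the identity.

A {\bf standard disc} is a closed disc in $\Sigma$ with smooth coordinates identifying it with a round Euclidean disc and $\mu$ with Lebesgue measure. Every open set contains one. The area-preserving homeomorphisms supported in the interior of a standard disc form a path-connected group, by the Alexander isotopy $g_t(z)=t\,g(z/t)$. In particular they belong to $\G$.

\subsection{Quasimorphisms}

A function $Q:\G\to\R$ is a {\bf quasimorphism of defect at most $\kappa$} if
\[|Q(gg')-Q(g)-Q(g')|\leq\kappa\qquad\text{for all }g,g'.\]
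Its {\bf homogenization} $q(g)=\lim_{m\to\infty}Q(g^m)/m$ satisfies $|q-Q|\leq\kappa$, so it has defect at most $4\kappa$. It is {\bf homogeneous}, meaning that $q(g^m)=m\,q(g)$ for $m\in\Z$, and it is additive on commuting elements. See \cite[Section 2.2]{Ca}.

\subsection{Winding numbers in an annulus}

Let $\mathbb A=[0,1]\times\R/\Z$, with universal cover $[0,1]\times\R$. A {\bf crossing path} is a path $a$ in $\mathbb A$ from $\{0\}\times\R/\Z$ to $\{1\}\times\R/\Z$. Its {\bf winding number} $w(a)\in\R$ is the total change of the second coordinate along a lift $\tilde a$.

\begin{lemma}\label{l:annulus}
Let $a$ and $b$ be crossing paths.
\begin{enumerate}
\item The path $a$ meets every non-contractible loop in $\mathbb A$.
\item If $|w(a)-w(b)|\geq m$ for an integer $m\geq1$, then $\tilde a$ meets at least $m$ distinct lifts of $b$. In particular, if $a$ and $b$ are disjoint then $|w(a)-w(b)|<1$.
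\item Let $a',b'$ be subpaths of $a,b$. If a lift of $a'$ meets two distinct lifts of $b'$, then a subpath of $a'$ and a subpath of $b'$ together form a non-contractible loop.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the fact that two paths in a rectangle whose endpoints alternate on the boundary must meet. A non-contractible loop lifts to a path running from one end of the strip to the other, which gives the first item.

For the second, let $s_0$ and $s_1$ be the differences between the second coordinates of $\tilde a$ and $\tilde b$ at their initial and final points. Then $\tilde a$ meets $\tilde b+(0,j)$ for every integer $j$ in the closed interval between $s_0$ and $s_1$. This interval has length $|w(a)-w(b)|$.

For the third, follow the lift of $a'$ from one lift of $b'$ to the other, and return along $b'$.
\end{proof}

\section{Walls and basic properties of twisting numbers}\label{s:walls}

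\subsection{Three annuli}\label{s:annuli}

After shrinking the set $U$ of Theorem~\ref{t:q}, we may assume that it is the interior of a standard disc of area less than $\frac12$. Choose closed round discs $B_1,B_2,B_3\subset U$ with distinct areas, placed as in a Venn diagram: for each $i$, some point outside $B_i$ lies in the interiors of the other two. We regard the index $i$ as an element of $\Z/3$.

Let $A_i\subset U$ be a thin closed round annulus whose inner boundary is $\partial B_i$. Polar coordinates identify $A_i$ with $\mathbb A$, so that $\partial B_i$ corresponds to $\{0\}\times\R/\Z$.

\begin{definition}
A {\bf wall} is a pair $W=(g,i)$ with $g\in\G$ and $i\in\Z/3$. We call $i$ its {\bf type}. Its {\bf annulus} is $g(A_i)$, identified with $\mathbb A$ through $g$. Its two {\bf sides} are the {\bf inside} $g(\Int B_i)$ and the {\bf outside} $g(\Sigma\setminus(B_i\cup A_i))$.

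A wall of type $i$ is {\bf adapted} to $P=(p_1,p_2,p_3,p_4)\in\Sigma^4$ if $p_i$ and $p_4$ lie outside it and the other two points lie inside it.
\end{definition}

The sides of a wall are open and path-connected. A path joining them has a subpath crossing the annulus. We say that such a subpath {\bf crosses} $W$, and write $w_W$ for its winding number. The group $\G$ acts on walls by $g'(g,i)=(g'g,i)$, and $w_{gW}(g\circ a)=w_W(a)$.

Let $\mathbf A_i=(\id,i)$, and put
\begin{align*}
\Omega&=\{P\in\Sigma^4:\ \mathbf A_1,\mathbf A_2,\mathbf A_3\text{ are all adapted to }P\},\\
E&=\{P\in\Sigma^4:\ \text{some point of $P$ lies in }A_1\cup A_2\cup A_3\}.
\end{align*}
As the widths of the annuli tend to zero, $\mu^4(E)$ tends to zero and $\mu^4(\Omega)$ tends to a positive number. We fix the annuli so thin that
\begin{equation}\label{e:thin1}
\mu^4(\Omega)>0,\qquad \mu^4(E)\leq\tfrac12\,\mu^4(\Omega),
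\end{equation}
and so that
\begin{equation}\label{e:thin2}
\text{the three intervals }\ [\mu(B_i),\,\mu(B_i\cup A_i)]\ \text{ are pairwise disjoint.}
\end{equation}

\subsection{Grids and their twisting numbers}

Let $\varepsilon=\min_i\mu(B_i)$. Each side of each wall has area at least $\varepsilon$. Fix $\delta>0$ such that every open ball of radius $3\delta$ in $\Sigma$ has area less than $\varepsilon$ and has path-connected complement.

By a {\bf graph} we mean a finite connected graph topologically embedded in $\Sigma$. It has {\bf size at most $M$} if it can be subdivided into at most $M$ edges, each of diameter at most $\delta$. Put
\[C(M)=(M+1)^2+1.\]
The next lemma is uniform over all walls, however wild, because walls have large sides.

\begin{lemma}\label{l:size}
Let $W$ be a wall. If $a$ and $b$ are embedded arcs crossing $W$, each contained in a graph of size at most $M$, then $|w_W(a)-w_W(b)|<C(M)$.
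\end{lemma}

\begin{proof}
Each of $a$ and $b$ is a concatenation of at most $M+1$ pieces of diameter at most $\delta$. Suppose that $|w_W(a)-w_W(b)|\geq C(M)$. By Lemma~\ref{l:annulus}, a lift of $a$ meets more than $(M+1)^2$ lifts of $b$. So one piece of it meets two distinct lifts of the same piece of $b$. This gives a loop of diameter at most $2\delta$ which is non-contractible in the annulus of $W$.

This loop lies in an open ball of radius $3\delta$. Neither side of $W$ is contained in that ball, since its area is less than $\varepsilon$. Hence the two sides are joined by a path in the complement of the ball. That path contains a crossing path which misses the loop, contradicting Lemma~\ref{l:annulus}.
\end{proof}

Fix the $1$-skeleton $\Gamma$ of a smooth triangulation of $\Sigma$ whose faces have area less than $\varepsilon$ and whose edges have diameter at most $\delta/2$. We take it transverse to the six circles bounding the $A_i$. Let $M_0$ be its number of edges, and put $C_0=C(M_0)$. A {\bf grid} is an element of
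\[\X=\{g(\Gamma):g\in\G\}.\]

The faces of a grid have area less than $\varepsilon$. So every grid meets both sides of every wall, and contains an embedded arc crossing it. For $x\in\X$ we define the {\bf twisting number}
\[\tau_W(x)=\inf\{w_W(a):\ a\subset x\text{ is an embedded arc crossing }W\}.\]
We have $\tau_{gW}(gx)=\tau_W(x)$. If $x=g\Gamma$, then Lemma~\ref{l:size} applied to $\Gamma$ and the wall $g^{-1}W$ shows that $\tau_W(x)$ is finite and that
\begin{equation}\label{e:grid}
|w_W(a)-\tau_W(x)|\leq C_0\qquad\text{for every embedded arc $a\subset x$ crossing $W$.}
\end{equation}

\subsection{Linked walls}

We call two walls $V,W$ {\bf linked} if each side of $V$ meets each side of $W$. Two walls of different types that are adapted to the same $P$ are linked, because each of the four intersections contains a point of $P$.

If $V$ and $W$ are linked, each side of $W$ contains a path crossing $V$. Define
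\[\tau_V(W)=\inf\{w_V(b):\ b\text{ crosses $V$ and lies in a side of }W\}.\]
This depends on $W$ only through its sides, and $\tau_{gV}(gW)=\tau_V(W)$. Paths in opposite sides of $W$ are disjoint. So, by Lemma~\ref{l:annulus}, every path $b$ in this definition satisfies
\begin{equation}\label{e:wall}
|w_V(b)-\tau_V(W)|\leq2.
\end{equation}
Put $C_1=C_0+4$.

\begin{lemma}\label{l:behr}
If $V$ and $W$ are linked, then every grid $x$ satisfies
\[|\tau_V(x)-\tau_V(W)|\leq C_1\qquad\text{or}\qquad|\tau_W(x)-\tau_W(V)|\leq C_1.\]
\end{lemma}

\begin{proof}
Suppose that the first inequality fails. Let $a\subset x$ be an embedded arc crossing $V$, and let $b$ be a path crossing $V$ that lies inside $W$. By \eqref{e:grid} and \eqref{e:wall}, $|w_V(a)-w_V(b)|\geq2$. By Lemma~\ref{l:annulus}, a subarc $a'$ of $a$ and a subpath of $b$ form a non-contractible loop in the annulus of $V$.

The outside of $W$ contains a path crossing $V$, so it meets this loop. It is disjoint from $b$, so it meets $a'$. The endpoints of $a'$ lie on $b$, and hence inside $W$. Therefore $a'$ has a subarc $a''$ crossing $W$.

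The arc $a''$ lies in the annulus of $V$. It is thus disjoint from any path $b'$ which crosses $W$ and lies in a side of $V$, and so $|w_W(a'')-w_W(b')|<1$. Now \eqref{e:grid} and \eqref{e:wall} give the second inequality.
\end{proof}

\subsection{Chains}

Fix a number $L>C_1$. Everything in this subsection and in Section~\ref{s:cont} holds for any such $L$; we will choose it in Section~\ref{s:comp}. Each wall determines two disjoint sets of grids,
\[W^-=\{x\in\X:\tau_W(x)<-L\},\qquad W^+=\{x\in\X:\tau_W(x)>L\}.\]
We write
\[V<W\qquad\text{if}\qquad V^+\cup W^-=\X .\]
This relation is $\G$-invariant. It implies that $V^-\subset W^-$ and $W^+\subset V^+$.

\begin{definition}
A {\bf $P$-chain} of length $m$ is a sequence of walls $W_1<W_2<\dots<W_m$, all adapted to $P$, such that the type of $W_{r+1}$ is the type of $W_r$ plus one in $\Z/3$. It {\bf runs from $X$ to $Y$}, where $X,Y\subset\X$, if $X\subset W_1^-$ and $Y\subset W_m^+$.

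We write $c_P(X,Y)\in\{0,1,\dots,\infty\}$ for the supremum of the lengths of such chains, taken to be $0$ if there are none. We omit the braces around a single grid.
\end{definition}

If a chain runs from $X$ to $Y$, then $X\subset W_r^-$ and $Y\subset W_r^+$ for every $r$. So any string of consecutive walls in it also runs from $X$ to $Y$. Note too that $c_{gP}(gX,gY)=c_P(X,Y)$.

The following proposition says that these numbers behave like lengths in a tripod.

\begin{prop}\label{p:tripod}
For all $P$ and all grids $x,y,z$,
\[c_P(x,y)-1\ \leq\ c_P(x,\{y,z\})+c_P(\{x,z\},y)\ \leq\ c_P(x,y)+5.\]
\end{prop}

\begin{proof}
Let $W_1<\dots<W_m$ run from $x$ to $y$. Let $r$ be the first index with $z\notin W_r^+$, or $m+1$ if there is none. The walls before $W_r$ run from $x$ to $\{y,z\}$. If $r<m$ then $z\in W_{r+1}^-$, so the walls after $W_r$ run from $\{x,z\}$ to $y$. This gives the first inequality.

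For the second, let $V_1<\dots<V_m$ run from $x$ to $\{y,z\}$, and let $W_1<\dots<W_l$ run from $\{x,z\}$ to $y$. We need a chain from $x$ to $y$ of length at least $m+l-5$. Both given chains run from $x$ to $y$, so we may assume that $m,l>5$. Put $V=V_m$, and choose $W\in\{W_1,W_2\}$ whose type differs from that of $V$. Then $V$ and $W$ are linked. We claim that
\begin{equation}\label{e:claim}
V^-\cap W^+=\emptyset .
\end{equation}

Since $x\in V^-$ and $z\in V^+$, the numbers $\tau_V(x)$ and $\tau_V(z)$ differ by more than $2C_1$. So one of them differs from $\tau_V(W)$ by more than $C_1$. Both $x$ and $z$ lie in $W^-$, so Lemma~\ref{l:behr} gives
\[\tau_W(V)<-L+C_1.\]
In the same way, $z\in W^-$ and $y\in W^+$, while both lie in $V^+$. Hence
\[\tau_V(W)>L-C_1.\]
A grid $t\in V^-\cap W^+$ would then satisfy $\tau_V(W)-\tau_V(t)>C_1$ and $\tau_W(t)-\tau_W(V)>C_1$. This contradicts Lemma~\ref{l:behr}, and proves \eqref{e:claim}.

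Now let $t$ be any grid. If $t\notin V^-$, then $t\in V_{m-1}^+$. Otherwise $t\notin W^+$ by \eqref{e:claim}, and so $t\in W_s^-$ for all $s\geq3$. This shows that $V_{m-1}<W_s$ for all $s\geq3$. Choose $s\in\{3,4,5\}$ so that the type of $W_s$ is the type of $V_{m-1}$ plus one. Then
\[V_1<\dots<V_{m-1}<W_s<\dots<W_l\]
is the required chain.
\end{proof}

\section{$C^0$ continuity}\label{s:cont}

In this section we define $q$ and prove the first two items of Theorem~\ref{t:q}. Let
\[\U=\{g\in\G:\ d_{C^0}(g,\id)<\delta/4\}.\]
This is a symmetric neighborhood of the identity.

\subsection{Maps close to the identity}

\begin{lemma}\label{l:small}
If $g\in\U$, then $c_P(\Gamma,g\Gamma)=c_P(g\Gamma,\Gamma)=0$ for all $P$.
\end{lemma}

\begin{proof}
The edges of $g\Gamma$ have diameter at most $\delta$, so both $\Gamma$ and $g\Gamma$ have size at most $M_0$. By Lemma~\ref{l:size}, $|\tau_W(\Gamma)-\tau_W(g\Gamma)|\leq C_0<2L$ for every wall $W$. So one of the two grids cannot lie in $W^-$ while the other lies in $W^+$.
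\end{proof}

\begin{lemma}\label{l:finite}
For any grids $x,y$, the function $P\mapsto c_P(x,y)$ is bounded and Borel measurable on $\Sigma^4$.
\end{lemma}

\begin{proof}
The first inequality of Proposition~\ref{p:tripod} gives
\[c_P(x,y)\leq c_P(x,z)+c_P(z,y)+1\]
for every grid $z$. Write $x=g\Gamma$ and $y=gu_1\cdots u_\ell\Gamma$ with $u_j\in\U$. Apply this inequality along the grids $gu_1\cdots u_j\Gamma$. By Lemma~\ref{l:small} and equivariance, we get $c_P(x,y)\leq\ell$ for all $P$.

Neither the relation $<$ nor the sets $W^\pm$ depend on $P$, and being adapted to a given wall is an open condition on $P$. So $\{P:c_P(x,y)\geq m\}$ is open for each $m$.
\end{proof}

\subsection{Definition of the quasimorphism}

Put $h_P(x,y)=c_P(x,y)-c_P(y,x)$.

\begin{lemma}\label{l:cocycle}
For all $P$ and all grids $x,y,z$, we have $|h_P(x,y)+h_P(y,z)+h_P(z,x)|\leq18$.
\end{lemma}

\begin{proof}
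Put $u_x=c_P(x,\{y,z\})$ and $v_x=c_P(\{y,z\},x)$, and define $u_y,v_y,u_z,v_z$ symmetrically. These numbers are finite by Lemma~\ref{l:finite}. Proposition~\ref{p:tripod} says that $c_P(x,y)-u_x-v_y\in[-5,1]$, and likewise for the other five ordered pairs. Hence both
\[c_P(x,y)+c_P(y,z)+c_P(z,x)\qquad\text{and}\qquad c_P(y,x)+c_P(z,y)+c_P(x,z)\]
are equal to $u_x+u_y+u_z+v_x+v_y+v_z$, up to errors in $[-15,3]$.
\end{proof}

By Lemma~\ref{l:finite}, we may define
\begin{equation}\label{e:Q}
Q(g)=\int_{\Sigma^4}h_P(\Gamma,g\Gamma)\,d\mu^4(P).
\end{equation}

\begin{proof}[Proof of the first two items of Theorem~\ref{t:q}]
We have $h_P(g\Gamma,gg'\Gamma)=h_{g^{-1}P}(\Gamma,g'\Gamma)$. Since $g$ preserves $\mu^4$, the integral of this function is $Q(g')$. Integrating Lemma~\ref{l:cocycle} for the grids $\Gamma$, $g\Gamma$ and $gg'\Gamma$ therefore shows that $Q$ is a quasimorphism of defect at most $18$. Let $q$ be its homogenization. Then $q$ has defect at most $72$, and
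\begin{equation}\label{e:qQ}
|q-Q|\leq18.
\end{equation}

By Lemma~\ref{l:small}, $Q$ vanishes on $\U$. If the support of $g$ has diameter less than $\delta/4$, then all powers of $g$ lie in $\U$, and so $q(g)=0$.

Continuity now follows by a standard argument of Shtern; compare \cite{EPP}. Fix $g\in\G$ and $m\geq1$. For $g'$ close enough to $g$ we have $g^{-m}g'^m\in\U$, and hence $|Q(g'^m)-Q(g^m)|\leq18$. By \eqref{e:qQ} and homogeneity, $|q(g')-q(g)|\leq54/m$.
\end{proof}

\section{The quasimorphism on a product of twists}\label{s:comp}

We now prove the third item of Theorem~\ref{t:q}. Fix a smooth function $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Let $T_i$ be given on $A_i\cong\mathbb A$ by
\[T_i(r,\theta)=(r,\theta+\chi(r)),\]
and by the identity elsewhere. This is an area-preserving diffeomorphism supported in $U$, so it lies in $\G$. Applying $T_i^m$ to a path crossing $\mathbf A_i$ adds $m$ to its winding number.

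\subsection{A single twist}

We first show that a power of $T_i$ can produce large twisting only in walls that are nearly parallel to $A_i$.

\begin{lemma}\label{l:single}
There is a constant $C_2>0$, depending only on the annuli $A_i$ and on $\Gamma$, with the following property. Let $W$ be a wall and let $m\in\Z$. If
\[|\tau_W(T_i^m\Gamma)-\tau_W(\Gamma)|>C_2,\]
then $W$ has type $i$, its inside is contained in $B_i\cup A_i$, and its outside is disjoint from $B_i$.
\end{lemma}

\begin{proof}
Extend the coordinate $r$ on $A_i$ to a continuous function $r:\Sigma\to[0,1]$, equal to $0$ on $B_i$ and to $1$ outside $B_i\cup A_i$. For $0<t<1$, let $y_t$ be the circle $r^{-1}(t)$. For $t=0,1$, let $y_t$ be the union of $\Gamma\cap r^{-1}(t)$ with the corresponding boundary circle of $A_i$.

Each $y_t$ is a connected finite graph, because $\Gamma$ is connected, meets both sides of $\mathbf A_i$, and is transverse to $\partial A_i$. Also $T_i(y_t)=y_t$. Let $M_1\geq M_0$ bound the sizes of these graphs for all $t$ and $i$, and put $C_2=2C(M_1)$.

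A side $S$ of a wall meets $y_t$ whenever $t\in r(S)$. This is clear for $0<t<1$. For $t=0$ or $1$, the connected set $S$ either meets the corresponding boundary circle or is contained in $r^{-1}(t)$. In the second case it meets $\Gamma$ there.

The images under $r$ of the two sides of $W$ are intervals. Suppose that they have a point $t$ in common. Then $y_t$ meets both sides, so it contains an embedded arc $a$ crossing $W$. By Lemma~\ref{l:size},
\[|w_W(a)-\tau_W(\Gamma)|\leq C(M_1).\]
The arc $T_i^{-m}a$ also lies in $y_t$, and it crosses $T_i^{-m}W$. Applying Lemma~\ref{l:size} to this wall, and using equivariance, gives
\[|w_W(a)-\tau_W(T_i^m\Gamma)|\leq C(M_1).\]
These two bounds contradict the hypothesis. So the intervals are disjoint.

The outside of $W$ has area greater than $\frac12$, so it meets $r^{-1}(1)$. Its interval is therefore the upper one. It follows that the inside of $W$ lies in $\{r<1\}\subset B_i\cup A_i$, and that the outside lies in $\{r>0\}=\Sigma\setminus B_i$. If $j$ is the type of $W$, comparing areas gives
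\[\mu(B_j)\leq\mu(B_i\cup A_i),\qquad\mu(B_i)\leq\mu(B_j\cup A_j).\]
By \eqref{e:thin2}, $j=i$.
\end{proof}

\subsection{Chains for a product of twists}

The walls $\mathbf A_i$ are pairwise linked, since $\Omega$ is non-empty. Let $C_3$ bound the numbers $|\tau_{\mathbf A_i}(\Gamma)|$ and $|\tau_{\mathbf A_i}(\mathbf A_j)|$ for $i\neq j$. None of $\Omega,C_1,C_2,C_3$ depends on $L$. We may therefore choose an integer $n$, then $L$, and then an integer $N$, so that
\begin{equation}\label{e:choices}
\frac{n-3}{4}\,\mu^4(\Omega)>20,\qquad L>\max(C_1,nC_2),\qquad N>L+C_1+C_3.
\end{equation}
Reading the indices of $T_k$ and $\mathbf A_k$ modulo $3$, put
\[f_k=T_1^{2N}T_2^{2N}\cdots T_k^{2N},\qquad x_k=f_k\Gamma\qquad(0\leq k\leq n),\]
with $f_0=\id$. We will show that $q(f_n)>0$. Note that every $f_k$ fixes every $P\notin E$.

\begin{lemma}\label{l:forward}
If $P\in\Omega$, then $c_P(x_0,x_n)\geq n$.
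\end{lemma}

\begin{proof}
Let $W_k=f_{k-1}T_k^N\mathbf A_k$ for $1\leq k\leq n$. This wall has type $k$. It is adapted to $P$, because $\mathbf A_k$ is and the twists fix $P$.

The wall $T_k^N\mathbf A_k$ has the same sides as $\mathbf A_k$. By equivariance, for $k<n$,
\begin{align*}
\tau_{W_k}(W_{k+1})&=\tau_{\mathbf A_k}(T_k^N\mathbf A_{k+1})\geq N-C_3>L+C_1,\\
\tau_{W_{k+1}}(W_k)&=\tau_{\mathbf A_{k+1}}(T_{k+1}^{-N}\mathbf A_k)\leq-N+C_3<-L-C_1.
\end{align*}
By Lemma~\ref{l:behr}, every grid lies in $W_k^+$ or in $W_{k+1}^-$. That is, $W_k<W_{k+1}$. Finally,
\[\tau_{W_1}(x_0)=\tau_{\mathbf A_1}(T_1^{-N}\Gamma)<-L,\qquad\tau_{W_n}(x_n)=\tau_{\mathbf A_n}(T_n^N\Gamma)>L.\]
So this chain runs from $x_0$ to $x_n$.
\end{proof}

In the opposite direction the types occur in the wrong cyclic order, so a chain can use at most every second twist.

\begin{lemma}\label{l:backward}
For every $P$ we have $c_P(x_n,x_0)\leq(n+1)/2$. If $P\notin\Omega\cup E$, then $c_P(x_n,x_0)\leq2$.
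\end{lemma}

\begin{proof}
Let $W_1<\dots<W_m$ be a $P$-chain from $x_n$ to $x_0$. For each $r$ we have $x_0\in W_r^+$ and $x_n\in W_r^-$. Let $s_r$ be the largest index with $x_{s_r}\in W_r^+$, and let $t_r$ be the smallest index greater than $s_r$ with $x_{t_r}\in W_r^-$.

Between these two indices $\tau_{W_r}$ changes by more than $2L>nC_2$, in at most $n$ steps. So there is $k_r$ with $s_r<k_r\leq t_r$ such that
\[|\tau_{W_r}(x_{k_r})-\tau_{W_r}(x_{k_r-1})|>C_2.\]
The pair $(x_{k-1},x_k)$ is the image of $(\Gamma,T_k^{2N}\Gamma)$ under $f_{k-1}$. Lemma~\ref{l:single} therefore applies to the wall
\[W_r'=f_{k_r-1}^{-1}W_r\]
and the twist $T_{k_r}$. In particular, the type of $W_r$ is $k_r$ modulo $3$.

Let $r\geq2$. Since $s_r\leq k_r-1<t_r$, we have $x_{k_r-1}\notin W_r^-$. As $W_{r-1}<W_r$, this gives $x_{k_r-1}\in W_{r-1}^+$. Hence $k_r-1\leq s_{r-1}<k_{r-1}$, that is, $k_r\leq k_{r-1}$. On the other hand, the condition on types in a chain says that $k_r\equiv k_{r-1}+1$ modulo $3$. Together these imply
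\[k_r\leq k_{r-1}-2.\]
All the $k_r$ lie between $1$ and $n$, so $m\leq(n+1)/2$.

Now suppose that $P\notin E$. Then $P$ is fixed by all the $f_k$, so each $W_r'$ is adapted to $P$. Let $i$ be its type. By Lemma~\ref{l:single}, the two points of $P$ inside $W_r'$ lie in $B_i\cup A_i$, and the two points outside it do not lie in $B_i$. No point of $P$ lies in $A_i$, so $\mathbf A_i$ is adapted to $P$. If $m\geq3$ then all three types occur in the chain, and hence $P\in\Omega$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t:q}}

By Lemmas~\ref{l:forward} and~\ref{l:backward},
\[h_P(\Gamma,f_n\Gamma)\ \geq\
\begin{cases}
(n-1)/2&\text{if }P\in\Omega,\\
-(n+1)/2&\text{if }P\in E,\\
-2&\text{otherwise.}
\end{cases}\]
Integrate over $P$. Using \eqref{e:thin1} and \eqref{e:choices}, we obtain
\[Q(f_n)\ \geq\ \frac{n-1}{2}\,\mu^4(\Omega)-\frac{n+1}{4}\,\mu^4(\Omega)-2\ =\ \frac{n-3}{4}\,\mu^4(\Omega)-2\ >\ 18.\]
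By \eqref{e:qQ}, $q(f_n)>0$. The map $f_n$ is a diffeomorphism supported in $U$, so this completes the proof of Theorem~\ref{t:q}, and hence of Theorem~\ref{t:main}. \qed

\section{Discussion and open questions}\label{s:questions}

\subsection{The disc and reflections}

Take $\Sigma=\RP^2$ and restrict $\Phi$ to the maps supported in a small metric disc. We obtain a surjective homomorphism from the group studied in \cite{CGHS} to $\R$. By Section~\ref{s:nonor}, it is invariant under conjugation by a reflection, and it vanishes on every twist about the centre, finite or infinite. So it is not an extension of the Calabi homomorphism, and it does not detect the examples of \cite{CGHS}.

In view of the result of Edtmair and Seyfaddini \cite{ES} for oriented surfaces, it is natural to ask the following.

\begin{question}
Is the abelianization of $\K(\Sigma)$ the same for all non-orientable surfaces? Is it the largest quotient of the abelianization for the disc on which reflections act trivially?
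\end{question}

\subsection{Other measures and higher dimensions}

By the Oxtoby--Ulam theorem \cite{OU}, a finite non-atomic Borel measure of full support on a closed surface is homeomorphic to a Riemannian area measure. Our results therefore hold for all such measures.

The dimension enters through Lemma~\ref{l:annulus}, which has no analogue when the dimension is at least three. This is consistent with Fathi's theorem. It also means that the method says nothing about symplectic homeomorphisms in higher dimensions.

\subsection{Regularity}

The infinite products used to prove Theorem~\ref{t:main} can be taken smooth away from one point, by choosing each $g_k$ to be a large power of the diffeomorphism from Theorem~\ref{t:q}. We have made no attempt to control their modulus of continuity at that point.

\begin{question}
For which $\alpha\in(0,1)$ is every area-preserving homeomorphism of $\RP^2$ that is $\alpha$-H\"older, with $\alpha$-H\"older inverse, a product of commutators in $\G(\RP^2)$?
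\end{question}

\end{document}
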